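\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\cK{{\mathcal K}}
\def\cI{{\mathcal I}}

\begin{document}

\title{{\Large Optimal distance bounds for well-distributed sets in curved norms}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the distances that a well-distributed set in $\R^d$ determines in the norm of a convex body $K$. Truncate the set at radius $q$ and thicken it to the critical dimension $d/2$. For every smooth well-curved $K$, we prove that Mattila's integral is $O(\log q)$ in the plane and $O(1)$ for $d\ge3$. Both bounds are optimal. They give $\Omega(q^2/\log q)$ and $\Omega(q^2)$ distances, respectively, separated by $1/q$. In the plane we also prove the Erd\H{o}s conjecture for well-distributed sets with no smoothness assumption on $K$, under a weak quantitative form of strict convexity.
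\end{abstract}

\section{Introduction}

The distance conjectures of Erd\H{o}s (\cite{Er}) and Falconer (\cite{Fa}) meet in the class of well-distributed sets. There they predict that the points in a ball of radius $q$ determine almost $q^2$ distances, as the integer lattice does. Iosevich and Rudnev (\cite{IR}) studied this problem through Mattila's criterion (\cite{Ma}), which asks for a mean square bound on spherical averages. For the Euclidean norm they conjectured a pointwise bound that would imply the criterion. They also showed that this pointwise bound fails for some smooth well-curved norms, which left the distance problem for such norms open.

We prove that Mattila's criterion nevertheless holds for all of these norms, in all dimensions, with the order of magnitude that it has for the lattice and the Euclidean ball. Our second result concerns rough planar norms, and its proof is elementary.

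Much has been learned about the Euclidean norm since \cite{IR}. Guth and Katz (\cite{GK}) proved that any $n$ points in the plane determine $\Omega(n/\log n)$ distances. Guth, Solomon and Wang (\cite{GSW}) obtained $q^{2-\varepsilon}$ separated distances for well-distributed planar sets. Both proofs use the group of rigid motions, which other norms lack. A proof of the Falconer conjecture was recently announced by OpenAI (\cite{OA}; see also \cite{BIY}, \cite{ILL}). It gives $q^{2-\varepsilon}$ Euclidean distances in our setting. That method may well adapt to smooth curved norms, but a theorem about dimensions above $d/2$ does not give the endpoint bounds below, and we do not use it.

For a prescribed non-Euclidean norm, the bounds known to us lose a power of $q$. In the plane, Garibaldi (\cite{Ga}) obtained $q^{3/2}$ for strictly convex norms. The theorem of Guth, Iosevich, Ou and Wang (\cite{GIOW}) gives $q^{8/5-\varepsilon}$ for smooth well-curved norms, and \cite{Al} gives $q^{12/7-\varepsilon}$ for $\ell^p$ with integer $p>2$. Iosevich and {\L}aba (\cite{IL}) investigated how the answer depends on the shape of the unit ball. Norms that are typical in the sense of Baire category were treated by Alon, Buci\'c and Sauermann (\cite{ABS}).

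Our main argument is modelled on the treatment of theta sums by Hardy and Littlewood (\cite{HL}), who alternate the inversion $t\mapsto1/t$ with reduction modulo one. A general well-distributed set has an inversion formula, but no periodicity. We replace periodicity by a form of the majorant principle (\cite[Chapter 7]{Mo}). The closest precedent we know is the work of Robert and Sargos (\cite{RS}), who iterate inversion and positivity for one-dimensional monomial sums, with a loss of an $\varepsilon$ in the exponent. Here the majorant step has constant exactly one, and this is what gives the correct power of the logarithm.

\subsubsection*{Setting and statement of results}

A set $A\subset\R^d$ is \emph{well-distributed} if its points are at least $c_A>0$ apart and it meets every cube of side $C_A$. Put $A_q=A\cap B(0,q)$, with $q$ large, so that $|A_q|\approx q^d$.

All convex bodies contain the origin in their interior; they need not be symmetric. We write $\|\cdot\|_K$ for the Minkowski functional, $K^*$ for the polar body, and
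$$\Delta_K(A_q)=\{\|a-b\|_K:\ a,b\in A_q\}.$$
Let $\cK$ be the class of convex bodies with $C^\infty$ boundary of everywhere positive Gaussian curvature. It is closed under $K\mapsto K^*$.

Constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $d,K,c_A,C_A$ and on fixed test functions. The symbols $\lessapprox$ and $\gtrapprox$ also allow a factor $C_\varepsilon q^\varepsilon$, for every $\varepsilon>0$. We write $e(x)=e^{2\pi ix}$ and
$$L(R)=\log(2R)\ \text{ if } d=2,\qquad L(R)=1\ \text{ if } d\ge3.$$

Fix a test function $\phi\ge0$ of integral one. As in \cite{IR}, the thickening of $A_q$ to dimension $d/2$ and its surface average are
\begin{equation}\label{mu}
d\mu(x)=\frac{q^{2d}}{|A_q|}\sum_{a\in A_q}\phi\big(q^2(x-a/q)\big)\,dx,\qquad
\sigma_{\mu,K}(t)=\int_{\partial K}|\widehat\mu(t\omega)|^2\,d\omega .
\end{equation}

\begin{theorem}\label{tone}
Let $d\ge2$, let $A\subset\R^d$ be well-distributed, and let $K\in\cK$. Then
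\begin{equation}\label{mat}
\int_0^\infty\sigma_{\mu,K}(t)^2\,t^{d-1}\,dt\;\lesssim\;L(q),
\end{equation}
and
\begin{equation}\label{quad}
\Big|\Big\{(a,b,a',b')\in A_q^4:\ \big|\|a-b\|_K-\|a'-b'\|_K\big|\le q^{-1}\Big\}\Big|\;\lesssim\;q^{4d-2}L(q).
\end{equation}
\end{theorem}

\begin{remark}
For $d\ge3$ both estimates are optimal for every $A$ and $K$. For $d=2$ they are attained by $\Z^2$ and the disc. See Section 3.
\end{remark}

\begin{corollary}\label{cor}
Let $A\subset\R^d$ be well-distributed, and suppose that $\partial K$ is $C^\infty$ and positively curved near some point. Then $\Delta_K(A_q)$ has a $q^{-1}$-separated subset of cardinality
$$\gtrsim q^2/\log q\quad\text{if } d=2,\qquad\qquad \gtrsim q^2\quad\text{if } d\ge3.$$
\end{corollary}

The corollary covers every convex body with $C^\infty$ boundary, and every $\ell^p$ norm with $1<p<\infty$. In the plane, smoothness can be dropped at the cost of a factor $q^\varepsilon$.

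\begin{theorem}\label{ttwo}
Let $K\subset\R^2$ be a convex body. Suppose that $\partial K$ contains an arc with the following property: for every $\varepsilon>0$ and all sufficiently small $\delta$, the tangent turns through an angle at least $\exp(-\delta^{-\varepsilon})$ along each subarc of length $\delta$. Then every well-distributed $A\subset\R^2$ satisfies
$$|\Delta_K(A_q)|\gtrapprox q^2.$$
\end{theorem}

Any modulus of convexity of power type is more than enough, and the curvature of $\partial K$ may vanish almost everywhere. Some hypothesis is needed, since the lattice determines only $O(q)$ distances when $K$ is the square $[-1,1]^2$.

\section{Proofs of theorems}

Both proofs use the following standard observation.

\begin{lemma}\label{tol}
Let $m$ be a finite measure on $\R^k$, and for $\delta_1,\dots,\delta_k>0$ put
$$E=(m\times m)\{(z,z'):\ |z_i-z_i'|\le\delta_i\ \text{ for all } i\}.$$
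If one of the tolerances $\delta_i$ is multiplied by $M\ge1$, then $E$ is multiplied by at most $C_kM$.
\end{lemma}

To see this, tile $\R^k$ by boxes $Q$ with sides $\delta_1,\dots,\delta_k$. Then $E\approx\sum_Qm(Q)^2$. We may take $M$ to be an integer, and by Cauchy--Schwarz, merging the boxes in groups of $M$ multiplies this sum by at most $M$.

\subsubsection*{Proof of Theorem \ref{tone}}

Call two even nonnegative measures $P,P^*$ on $\R^d$ a \emph{dual pair} if each gives mass $O(1)$ to every unit ball and
\begin{equation}\label{dual}
\int g\,dP=\int\widehat g\,dP^*\qquad\text{for all Schwartz functions } g.
\end{equation}
Since the measures are even, the definition is symmetric in $P$ and $P^*$. Write $F=\|\cdot\|_K$.

\begin{proposition}\label{main}
If $K\in\cK$ and $P,P^*$ is a dual pair, then for $R\ge1$,
$$(P\times P)\big\{(h,h'):\ F(h),F(h')\le R,\ \ |F(h)-F(h')|\le R^{-1}\big\}\;\lesssim\;R^{2d-2}L(R).$$
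\end{proposition}

We prove the proposition in three steps and deduce the theorem in a fourth.

Put $F^*=\|\cdot\|_{K^*}$, $H=F^2/2$ and $H^*=(F^*)^2/2$. The functions $H$ and $H^*$ are Legendre transforms of each other. Away from the origin they are smooth, with positive definite Hessians. Their gradients are mutually inverse maps, and $F(\nabla H^*(\eta))=F^*(\eta)$. The weights
$$w=(\det\nabla^2H)^{1/4},\qquad w^*=(\det\nabla^2H^*)^{1/4}$$
are positive and homogeneous of degree zero, and $w(\nabla H^*(\eta))=1/w^*(\eta)$.

Fix a nonnegative $\psi\in C_0^\infty(0,\infty)$ equal to one on $[1/8,1]$, and define
\begin{equation}\label{S}
S(t,\rho)=\int\psi\big(F(h)/\rho\big)\,w(h)\,e\big(tH(h)\big)\,dP(h),\qquad
\Phi(t,\rho)=\rho^{-d}|S(t,\rho)|^2 .
\end{equation}
The function $\Phi$ is even in $t$, and trivially $|S(t,\rho)|\lesssim(1+\rho)^d$. A star on any quantity means that $K,P$ are replaced by $K^*,P^*$. Every statement in Steps 1--3 remains true with starred and unstarred quantities interchanged.

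\medskip
{\sf Step 1.} We claim that for $\rho\ge1$,
\begin{equation}\label{inv}
\Phi(t,\rho)=\Phi^*(1/t,\,t\rho)+O\big((t\rho)^{d-2}\big)\qquad\text{if } \rho^{-1}\le t\le1,
\end{equation}
and
\begin{equation}\label{low}
\int_0^{1/\rho}\Phi(t,\rho)\,dt\;\lesssim\;\rho^{d-2}.
\end{equation}

Let $t>0$, put $T=t\rho$ and $N=t\rho^2$, and let $g$ be the integrand in (\ref{S}). Then
$$\widehat g(T\eta)=\rho^d\int\psi(F(y))\,w(y)\,e\big(N(H(y)-y\cdot\eta)\big)\,dy .$$
Suppose that $N\ge1$. If $F^*(\eta)$ lies in a fixed compact neighborhood of the support of $\psi$ in $(0,\infty)$, the phase has the single nondegenerate critical point $y=\nabla H^*(\eta)$. Its value there is $-H^*(\eta)$, and $w(y)(\det\nabla^2H(y))^{-1/2}=w^*(\eta)$. For all other $\eta$, the gradient of the phase is $\gtrsim1+|\eta|$ on the support of the integrand. Stationary and non-stationary phase (\cite[Theorems 7.7.5 and 7.7.1]{Ho}) therefore give, for all $\eta$,
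$$\widehat g(T\eta)=t^{-d/2}\Big[e(d/8)\,\psi(F^*(\eta))\,w^*(\eta)\,e\big(-NH^*(\eta)\big)+O\big(N^{-1}(1+|\eta|)^{-d-1}\big)\Big].$$
Note that $NH^*(\eta)=H^*(T\eta)/t$. By (\ref{dual}),
\begin{equation}\label{fe}
S(t,\rho)=t^{-d/2}\Big[e(d/8)\,\overline{S^*(1/t,T)}+O\big(N^{-1}(1+T)^d\big)\Big].
\end{equation}

If $\rho^{-1}\le t\le1$, then $1\le T\le\rho$ and $N\ge T^2$. Squaring (\ref{fe}) and using $|S^*|\lesssim T^d$ gives $\Phi(t,\rho)=\Phi^*(1/t,T)+O(T^d/N)$, which implies (\ref{inv}).

If $\rho^{-2}\le t\le\rho^{-1}$, then (\ref{fe}) gives $\Phi(t,\rho)\lesssim(t\rho)^{-d}$. For $t\le\rho^{-2}$ we use $\Phi\lesssim\rho^d$. Integrating these two bounds proves (\ref{low}).

\medskip
{\sf Step 2.} We now prove the majorant inequality. Let $\Lambda(t)=\frac32(1-|t|)_+^2$. This is a probability density, and
$$\widehat\Lambda(s)=\frac{6(x-\sin x)}{x^3},\qquad x=2\pi s .$$
Thus $\widehat\Lambda$ is positive, equals $1-O(s^2)$ near zero, and is $\approx s^{-2}$ at infinity. Hence
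\begin{equation}\label{lam}
\widehat\Lambda(s)\ge(1+C_0s^2)^{-1}
\end{equation}
for some absolute $C_0$. For a constant $D\ge2$ to be chosen, set
$$\Lambda_D(t)=D\Lambda(Dt),\qquad \cE(\rho)=\int_\R\Lambda_D(t)\,\Phi(t,\rho)\,dt,\qquad v(x)=(x+1/x)^{-d-1}.$$

Let $\nu_\rho$ be the push-forward under $H$ of the nonnegative measure $\psi(F/\rho)\,w\,dP$. For every integrable $W$,
\begin{equation}\label{pos}
\int W(u)\,\Phi(u,\rho)\,du=\rho^{-d}\iint\widehat W(s-s')\,d\nu_\rho(s)\,d\nu_\rho(s').
\end{equation}

\begin{lemma}\label{maj}
There is $D=D(d)\ge2$ such that for all $\lambda,\rho>0$, the function
$$W(u)=2\Lambda_D(1/u)\,u^{-2}\,v(\lambda u)\,{\bf 1}_{u>0}$$
satisfies
$$\int W(u)\,\Phi(u,\rho)\,du\;\le\;\cE(\rho)\int W(u)\,du.$$
\end{lemma}

\begin{proof}
By (\ref{pos}), it suffices to show that $|\widehat W(s)|\le\widehat\Lambda(s/D)\int W$. We have $W(u)=D^{-1}V(u/D)$, where $V$ vanishes for $u<1$ and
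$$V(u)=3(1-1/u)^2\,u^{-2}\,v(\lambda Du)\qquad\text{for } u\ge1.$$
The function $V$ is $C^1$ on $\R$. Since $x|v'(x)|+x^2|v''(x)|\lesssim v(x)$, we have
$$|V''(u)|+V'(u)^2/V(u)\lesssim u^{-2}v(\lambda Du)\qquad\text{for } u>1.$$
As $v(2x)\approx v(x)$, the integral of the right-hand side over $u>1$ is comparable to its integral over $u>2$, and so is $O(\int V)$. These constants do not depend on $\lambda$ or $D$.

Normalize so that $\int V=1$. Two integrations by parts give $|\widehat V(s)|\lesssim s^{-2}$. For bounded $s$ we use the Fisher information argument of \cite{Zh}. Write $|\widehat V(s)|=\int V\cos\vartheta\,du$, where $\vartheta=2\pi su+\vartheta_0$. Then
$$2\pi|s|\,|\widehat V(s)|=\Big|\int V'\sin\vartheta\Big|\lesssim\Big(\int V\sin^2\vartheta\Big)^{1/2}\le\big(1-|\widehat V(s)|^2\big)^{1/2},$$
so $|\widehat V(s)|\le(1+cs^2)^{-1/2}$. The two bounds together give $|\widehat V(s)|\le(1+c_0s^2)^{-1}$ for some $c_0=c_0(d)>0$. Finally $\widehat W(s)=\widehat V(Ds)$, so by (\ref{lam}) any $D\ge2$ with $c_0D^4\ge C_0$ will do.
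\end{proof}

{\sf Step 3.} Fix this $D$. For $R>0$ define
$$\cM(R)=\int_1^\infty\cE(\rho)\,v(\rho/R)\,\frac{d\rho}\rho .$$
The trivial bound $\cE(\rho)\lesssim\rho^d$ gives $\cM(R)\lesssim(1+R)^d$. By (\ref{inv}) and (\ref{low}), for $\rho\ge1$,
$$\cE(\rho)\le2\int_{t\ge1/\rho}\Lambda_D(t)\,\Phi^*(1/t,t\rho)\,dt+C\rho^{d-2}.$$
Insert this in the definition of $\cM$, and change variables to $u=1/t$ and $T=t\rho$. The region of integration becomes $u\ge D$, $T\ge1$. For $R\ge1$ we obtain
$$\cM(R)\le\int_1^\infty\int_D^\infty2\Lambda_D(1/u)\,u^{-2}\,v(uT/R)\,\Phi^*(u,T)\,du\,\frac{dT}T+CR^{d-2}.$$
Lemma \ref{maj}, with $\lambda=T/R$, allows us to replace $\Phi^*(u,T)$ by $\cE^*(T)$. Integrating first in $T$ then gives
\begin{equation}\label{rec}
\cM(R)\le\int_D^\infty2\Lambda_D(1/u)\,u^{-2}\,\cM^*(R/u)\,du+CR^{d-2}.
\end{equation}
The weight in (\ref{rec}) has integral $2\int_0^{1/D}\Lambda_D=1$. Let $M(R)$ be the supremum of $\cM$ and $\cM^*$ on $(0,R]$. Then $M(1)\lesssim1$, and (\ref{rec}) and its starred version give
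$$M(R)\le M(R/D)+CR^{d-2}\qquad(R\ge1).$$
By iteration,
\begin{equation}\label{Mb}
\cM(R)+\cM^*(R)\lesssim R^{d-2}L(R)\qquad(R\ge1).
\end{equation}

Consider now the pairs $(h,h')$ in Proposition \ref{main}. Those with $F(h),F(h')\le2$ have measure $O(1)$. For every other pair there is a number $R'=2^{-j}R\ge2$, with $j\ge0$, such that $F(h),F(h')\in[R'/4,R']$. Also $|H(h)-H(h')|\le1$. Since $\widehat\Lambda>0$, formula (\ref{pos}) shows that the pairs with a given $R'$ have measure $\lesssim(R')^d\cE(\rho)$ for every $\rho\in[R',2R']$. Their measure is therefore $\lesssim(R')^d\cM(R')$. Summing over $j$ and using (\ref{Mb}) proves the proposition.

\medskip
{\sf Step 4.} Take
$$P=\frac1{|A_q|}\sum_{a,b\in A_q}\delta_{a-b},\qquad dP^*(\xi)=\frac1{|A_q|}\Big|\sum_{a\in A_q}e(a\cdot\xi)\Big|^2d\xi .$$
These measures satisfy (\ref{dual}). As $A$ is separated, $P$ gives mass $O(1)$ to every unit ball. The same is true of $P^*$: apply (\ref{dual}) with $\widehat g$ a translate of a fixed nonnegative bump function. So $P,P^*$ is a dual pair, with constants independent of $q$. Proposition \ref{main} with $R=Cq$, together with Lemma \ref{tol}, gives (\ref{quad}).

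To prove (\ref{mat}), put $m_j=\int_{j-1\le F(\xi)<j}|\widehat\mu(\xi)|^2d\xi$ for $j\ge1$, and let $n$ be a large integer. Choose a test function $\chi$ equal to one on a fixed ball containing the support of $\mu$. Then $|\widehat\mu|^2\lesssim|\widehat\mu|^2*|\widehat\chi|$, and integration over $t\,\partial K$ gives
\begin{equation}\label{loc}
t^{d-1}\sigma_{\mu,K}(t)\lesssim\sum_{j\ge1}(1+|t-j|)^{-n}m_j\qquad(t\ge1).
\end{equation}
Hence the integral in (\ref{mat}) is $\lesssim1+\sum_jj^{1-d}m_j^2$. By (\ref{mu}),
\begin{equation}\label{mj}
m_j\lesssim(1+j/q^2)^{-n}\,P^*\{(j-1)/q\le F<j/q\}.
\end{equation}
In particular, $\sum_{j\le q}m_j\lesssim1$. For $R=2,4,8,\dots$, apply Proposition \ref{main} to the body $K$ and the pair $P^*,P$. With Lemma \ref{tol}, it gives
$$\sum_{qR/2<j\le qR}j^{1-d}m_j^2\lesssim(qR)^{1-d}\,(1+R/q)^{1-2n}\,R^{2d-2}L(R).$$
The right-hand side equals $(R/q)^{d-1}(1+R/q)^{1-2n}L(R)$, and its sum over $R$ is $O(L(q))$. This completes the proof of Theorem \ref{tone}.

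\subsubsection*{Proof of Theorem \ref{ttwo}}

We bound coincidences between long distances by approximate coincidences between shorter ones. This descent is related to the induction on scales in \cite{GSW}, but it needs neither rigid motions nor the Fourier transform.

After a linear change of variables, the given arc contains the directions $(1,\theta)$, $0\le\theta\le1$. The set $A_q$ becomes a separated set $X\subset B(0,Cq)$. There are $\gtrsim q^4$ pairs $(x,y)\in X^2$ for which $h=y-x$ has $h_1>0$ and slope $h_2/h_1\in[0,1)$.

Let $f(\theta)=\|(1,\theta)\|_K$, let $f'$ be its left derivative, and let $\kappa$ be the measure $f''$. On $[0,1]$ we have $f\approx1$ and $|f'|\lesssim1$. Define linear forms
$$\tau_\theta(h)=h_2-\theta h_1,\qquad \ell_\theta(h)=f(\theta)h_1+f'(\theta)\tau_\theta(h).$$
If $h_1>0$ and $\theta$ is the slope of $h$, then $\|h\|_K=\ell_\theta(h)$. Integration by parts gives, for all $h$ and all $\alpha<\beta$,
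\begin{equation}\label{ell}
\ell_\beta(h)-\ell_\alpha(h)=\int_{[\alpha,\beta)}\tau_\theta(h)\,d\kappa(\theta).
\end{equation}
The form $\ell_\theta$ is a normal to $K$ at the boundary point in direction $(1,\theta)$, and has length $\approx1$. So by (\ref{ell}), the tangent turns through an angle $O(\kappa(I))$ along the arc corresponding to an interval $I$.

\medskip
{\sf Step 1.} Fix an integer $m\ge2$, on which constants may now depend. Put $n=m^2$ and $k=\lceil q^{1/n}\rceil$, so that $k^n\approx q$. A \emph{cell of level $j$} is an interval $[ik^{-j},(i+1)k^{-j})\subset[0,1)$. For a cell $I$, write $\tau_I,\ell_I$ for the forms at its left endpoint.

To a cell of level $n$, with ancestors $I_0\supset\dots\supset I_n$, attach the powers of two $r_0\ge\dots\ge r_n$ such that
$$r_j\le\kappa(I_j)<2r_j .$$
By hypothesis, $\exp(-q^\varepsilon)\lesssim r_j\lesssim1$ for every $\varepsilon>0$ and large $q$. Thus only $\lessapprox1$ sequences $(r_j)$ occur. Fix one for which the set $G$ of pairs with slope in the corresponding cells has $|G|\gtrapprox q^4$. Let $\cI_j$ be the family of ancestors of level $j$ of these cells.

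For $(x,x',y,y')\in X^4$ write $h=y-x$ and $h'=y'-x'$. Let $E_j$ be the number of choices of such a quadruple and of cells $I,I'\in\cI_j$ with
\begin{equation}\label{plank}
|\tau_I(h)|\le1,\qquad|\tau_{I'}(h')|\le1,\qquad|\ell_I(h)-\ell_{I'}(h')|\le r_j,\qquad|h_1|\le k^j .
\end{equation}
For fixed $I,I'$, each of these four expressions is the difference of the values of a linear function at $(y,y')$ and at $(x,x')$. So Lemma \ref{tol} applies to each tolerance.

If $(x,y)\in G$ has slope in $I\in\cI_n$, then $|\tau_\theta(h)|\lesssim1$ on $I$. By (\ref{ell}), $\|h\|_K=\ell_I(h)+O(r_n)$. Hence there are $O(E_n)$ pairs of elements of $G$ with equal distances, and by Cauchy--Schwarz,
\begin{equation}\label{cs}
|\Delta_K(A_q)|\gtrsim|G|^2/E_n .
\end{equation}

{\sf Step 2.} We claim that for $0\le j\le n$,
\begin{equation}\label{desc}
E_j\lesssim k^m\Big(k^{2j+4}q^4+\log q\sum_{2\le i\le j-m}k^{j-i+1}E_i\Big).
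\end{equation}
By Lemma \ref{tol}, we may lower the last tolerance in (\ref{plank}) to $k^{j-m}$ at the cost of a factor $O(k^m)$. The first three conditions imply
$$1+|h_1'|\approx1+|h_1|,\qquad|h|+|h'|\lesssim1+|h_1| .$$
There are $O(k^4q^4)$ quadruples with $|h|,|h'|\lesssim k$, and at most $k^{2j}$ pairs of cells. So the case $|h_1|\le k$ accounts for the first term in (\ref{desc}).

Suppose that $k^{i-1}<|h_1|\le k^i$, where $2\le i\le j-m$. Then $|h_1'|\approx|h_1|$. Let $J,J'\in\cI_i$ be the ancestors of $I,I'$. We have $|\tau_\theta(h)|\lesssim1$ on $J$ and $|\tau_\theta(h')|\lesssim1$ on $J'$. By (\ref{ell}),
$$|\ell_J(h)-\ell_{J'}(h')|\lesssim r_i .$$
Lemma \ref{tol} shows that there are $O(E_i)$ choices of the quadruple together with $J,J'$. It remains to show that each choice arises from $O(N\log q)$ pairs $I,I'$, where $N=k^{j-i+1}$.

Put $s(I)=\max(N^{-1},\inf_{\theta\in I}|\tau_\theta(h)|)$, and define $s'(I')$ in the same way from $h'$. By symmetry, assume that $s'(I')\le s(I)$. Then $s\le s(I)<2s$ for one of the $O(\log q)$ numbers $s=2^b/N\lesssim1$, $b\ge0$.

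As a function of $\theta$, $\tau_\theta(h')$ is linear, with slope of size $\gtrsim k^{i-1}$. So only $O(sN)$ cells $I'$ have $s'(I')<2s$. If $s=1/N$, the same reasoning leaves $O(1)$ cells $I$.

If $s\ge2/N$, then $|\tau_\theta(h)|\ge s$ on each cell $I$ under consideration. Take two such cells $I_1<I_2$ on the same side of the zero of $\tau_\theta(h)$. The integrand in (\ref{ell}) has constant sign between them, so
$$|\ell_{I_2}(h)-\ell_{I_1}(h)|\ge s\,\kappa(I_1)\ge s\,r_j .$$
For each $I'$, the third condition in (\ref{plank}) therefore leaves $O(1/s)$ cells $I$. In either case a given $s$ contributes $O(N)$ pairs, and (\ref{desc}) follows.

\medskip
{\sf Step 3.} With $e_j=k^{-2j}q^{-4}E_j$, inequality (\ref{desc}) gives
$$e_j\lesssim k^{m+4}+k\log q\,\max_{2\le i\le j-m}e_i ,$$
where an empty maximum is zero. Starting from $j=n=m^2$, the iteration stops after at most $m$ steps. Thus $e_n\lesssim k^{2m+4}\log^mq$, that is,
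$$E_n\lesssim q^{6+(2m+4)/m^2}\log^mq .$$
Since $m$ is arbitrary, (\ref{cs}) proves Theorem \ref{ttwo}.

\section{Consequences for distance sets and surface averages}

\subsubsection*{Proof of Corollary \ref{cor}}

We first reduce to the class $\cK$. Suppose that $\partial K$ is smooth and positively curved near $h_0$. Put $H=\frac12\|\cdot\|_K^2$ and $Q(h)=\frac12\nabla^2H(h_0)h\cdot h$. The form $Q$ is positive definite, and by homogeneity $H-Q$ vanishes to third order on the ray through $h_0$.

Let $\chi$ be a smooth cutoff to the cone of aperture $\delta$ about this ray, homogeneous of degree zero and equal to one on a smaller cone $\Gamma$. The Hessian of $Q+\chi(H-Q)$ differs from that of $Q$ by $O(\delta)$. For small $\delta$, this function is therefore $\frac12\|\cdot\|_{K'}^2$ for some $K'\in\cK$, and $\|\cdot\|_{K'}=\|\cdot\|_K$ on $\Gamma$.

As $A$ is well-distributed, $\gtrsim q^{2d}$ pairs $(a,b)\in A_q^2$ have $a-b\in\Gamma$. Suppose that their distances meet $n$ of the intervals $[j/q,(j+1)/q)$. By Cauchy--Schwarz and (\ref{quad}) for $K'$,
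$$q^{4d}\lesssim n\,q^{4d-2}L(q).$$
Choosing one distance from every second such interval proves the corollary.

\subsubsection*{Sharpness}

All the distances lie in $[0,Cq]$. So at most $O(q^2)$ of them are $q^{-1}$-separated, and the left-hand side of (\ref{quad}) is always $\gtrsim q^{4d-2}$. The integral in (\ref{mat}) is always $\gtrsim1$, because $\sigma_{\mu,K}(t)\approx1$ for small $t$. Thus Theorem \ref{tone} and Corollary \ref{cor} are optimal for $d\ge3$.

In the plane, take $A=\Z^2$ and let $K$ be the unit disc. Let $r(n)$ be the number of representations of $n$ as a sum of two squares. Classically, $\sum_{n\le x}r(n)^2\approx x\log x$, so the number of quadruples with equal distances is $\gtrsim q^6\log q$. Moreover, $|\widehat\mu|\gtrsim1$ on a disc of fixed radius about each point of $q\Z^2\cap B(0,cq^2)$. Hence $t\sigma_{\mu,K}(t)\gtrsim r(n)$ on disjoint intervals of fixed length about the points $t=q\sqrt n$, $1\le n\le c^2q^2$. The integral in (\ref{mat}) is therefore $\gtrsim\log q$.

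\subsubsection*{The pointwise conjecture}

For the Euclidean ball, Iosevich and Rudnev conjectured that $\sigma_{\mu,K}(t)\lessapprox t^{-d/2}$ for every $t$. For a planar body with a parabolic arc, they showed that the lattice gives $\sigma_{\mu,K}(t)\gtrsim t^{-3/4}$ at suitable $t=q^2$. Our method treats all $K\in\cK$ alike and does not decide their conjecture. It does give the conjectured decay in $L^p$ mean, for a range of $p$ that grows with the dimension.

\begin{proposition}
In the setting of Theorem \ref{tone}, let $d\ge3$ and $2\le p<d$. Then
$$\frac1{q^2}\int_{q^2}^{2q^2}\big(t^{d/2}\sigma_{\mu,K}(t)\big)^p\,dt\;\lesssim_p\;1 .$$
\end{proposition}

\begin{proof}
Take any dual pair, a large $R$, and an integer $\lambda\ge1$. For $U\ge1$, apply (\ref{pos}) to a smooth majorant of the indicator function of $[U,2U]$. By (\ref{lam}), this gives $\int_U^{2U}\Phi^*(u,T)\,du\lesssim U\cE^*(T)$. Now use (\ref{inv}), the change of variables $u=1/t$, $T=t\rho$, and (\ref{Mb}). We obtain
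$$\int_R^{2R}\int_{1/\rho\le t\le1/\lambda}\Phi(t,\rho)\,dt\,\frac{d\rho}\rho\;\lesssim\sum_{U=2^i\lambda\le2R}U^{-1}(R/U)^{d-2}\;\lesssim\;R^{d-2}\lambda^{1-d},$$
the sum being over $i\ge0$. Fix $\rho\in[R,2R]$ for which the inner integral obeys this bound, and write $\nu=\nu_\rho$. Then $|\widehat\nu(t)|^2=\rho^d\Phi(t,\rho)$.

Choose real Schwartz functions $\beta$ and $\varphi$ as follows: $\widehat\beta=1$ on $[-1,1]$, while $\varphi\ge{\bf 1}_{[-1,1]}$ and $\widehat\varphi$ is supported in $[-1,1]$. Put $\nu_0=\nu*\rho^{-1}\beta(\cdot/\rho)$. Every interval of length $R$ has $\nu$-mass $O(R^{d-1})$, so $|\nu_0|\lesssim R^{d-2}$. By Plancherel's theorem, the function $g=(\nu-\nu_0)*\lambda^{-1}\varphi(\cdot/\lambda)$ satisfies
$$\|g\|_2^2\lesssim R^{2d-2}\lambda^{1-d}.$$

Suppose that an interval $Z=[i\lambda,(i+1)\lambda)$ has $\nu(Z)\ge C\lambda R^{d-2}$, with $C$ large. Then $g\ge\nu(Z)/(2\lambda)$ on $Z$. So the sum of $\nu(Z)^2$ over these intervals is $O(R^{2d-2}\lambda^{2-d})$. It follows that the numbers
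$$b_j=P\{R/4\le F\le R,\ \ j\le H<j+1\},\qquad 0\le j\le R^2,$$
exceed $C'\lambda R^{d-2}$ for only $O(R^2\lambda^{-d})$ values of $j$. As $p<d$, we conclude that $\sum_jb_j^p\lesssim R^{2+p(d-2)}$.

Apply this to the pair $P^*,P$ from Step 4 of the proof of Theorem \ref{tone}, for a bounded number of values $R\approx q$. By (\ref{mj}), the sum of $m_j^p$ over $q^2/2\le j\le4q^2$ is $O(q^{2+p(d-2)})$. The other values of $j$ contribute negligibly to (\ref{loc}) when $q^2\le t\le2q^2$, and the proposition follows.
\end{proof}

\subsubsection*{Two open problems}

The quantitative hypothesis of Theorem \ref{ttwo} was used only to limit the number of sequences $(r_j)$. We have not been able to remove it.

\begin{question}
Does $|\Delta_K(A_q)|\gtrapprox q^2$ hold for every strictly convex $K\subset\R^2$ and every well-distributed $A$?
\end{question}

The planar sharpness example relies on the arithmetic of a quadratic form. It is natural to ask whether this is the only source of the logarithm.

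\begin{question}
Let $K\in\cK$ be a planar body with real analytic boundary that is not an ellipse. Do (\ref{mat}) and (\ref{quad}) hold with $L(q)$ replaced by $1$?
\end{question}

\end{document}
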